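\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mthma}{Theorem~A}
\newtheorem*{mthmb}{Theorem~B}
\newtheorem*{mthmc}{Theorem~C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Undecidability for fillings of open books and braids]
{Undecidability for fillings of planar open books and braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Stein fillings of a contact $3$--manifold cannot in general be classified. There is a planar contact $3$--manifold with a computable sequence of simply connected Stein fillings, all homeomorphic to each other, for which no algorithm decides whether a given member is symplectomorphic to the first one. We also show that Hurwitz equivalence is undecidable for the quasipositive factorizations of a single braid, and that so is smooth isotopy for the complex curves in the $4$--ball bounded by a single transverse link. Finally, the isomorphism problem for Lefschetz fibrations over the sphere is undecidable, even when the genus and the number of critical points are fixed. This answers a question of Auroux.
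\end{abstract}

\maketitle

\section{Introduction}

The works of Giroux \cite{Gi}, Loi--Piergallini \cite{LP} and Akbulut--Ozbagci \cite{AO} turn the study of Stein fillings into the study of products of positive Dehn twists. The translation is at its best for planar open books. By a theorem of Wendl \cite{We1}, every Stein filling then comes from a factorization of one fixed monodromy, and this has produced complete lists of fillings in many cases (e.g.\ \cite{PV, Ka}). Baykur and Van Horn-Morris \cite{BV} proved that the fillings of a planar contact $3$--manifold have only finitely many homology groups. They also found genus--$1$ open books and $4$--braids with infinitely many fillings of small topology. Recently Baykur \cite{Ba} found planar contact $3$--manifolds with infinitely many Stein fillings, distinguished by their fundamental groups, and Ozbagci \cite{Oz} found examples where these are rational homology balls.

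Behind these results lies the question of whether the fillings of a given contact $3$--manifold can be classified at all. Infinitely many fillings would not rule this out, and one could hope that the planar case, or at least its simply connected part, remains tractable. We show that it does not.

\begin{mthma}
There is a contact $3$--manifold $(Y,\xi)$, supported by a planar open book with seven binding components, and a computable sequence $X_0,X_1,\dots$ of Stein fillings of $(Y,\xi)$ with the following properties.
\begin{enumerate}[\rm (1)]
\item Each $X_n$ is simply connected, and is homeomorphic to $X_0$ by a map which is the identity on $Y$ and preserves the first Chern class.
\item No algorithm decides, given $n$, whether $X_n$ is Stein deformation equivalent to $X_0$. The same holds for the questions of whether their completions are symplectomorphic, and of whether a specified class in $H_2(X_n)$ is represented by a Lagrangian sphere.
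\end{enumerate}
\end{mthma}

\noindent Markov's theorem \cite{Mar} on the homeomorphism problem for $4$--manifolds rests on the fundamental group, which is of no use here. Seidel \cite{Se1} and McLean \cite{McL} proved undecidability results for simply connected symplectic manifolds of high dimension, using symplectic cohomology. To our knowledge, Theorem~A is the first undecidability result for the classification of simply connected symplectic $4$--manifolds, open or closed.

The group which carries the undecidable problem is the monodromy group of a planar Lefschetz fibration. Using holomorphic spheres, we show that a Lagrangian sphere forces two of the Dehn twists to be conjugate \emph{within this group} (Proposition~\ref{sphere}). We then map the mapping class group onto a product of two free groups, so that the monodromy group maps to a fiber product of the kind introduced by Mihailova \cite{Mih}. The kernel of this map contains a positive relation (Lemma~\ref{kernel}), and this lets us carry out the construction with positive twists and a fixed boundary. As in \cite{BV, Ba}, the fillings differ by partial conjugations.

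\smallskip
Our second topic is quasipositive braids, whose factorizations describe complex curves in the $4$--ball \cite{Ru}. A $3$--braid has finitely many Hurwitz classes of quasipositive factorizations \cite{Or}, while a $4$--braid can have infinitely many \cite{BV}.

\begin{mthmb}
There is a braid for which no algorithm decides whether two of its quasipositive factorizations are Hurwitz equivalent. Nor can one decide whether the corresponding complex curves in the $4$--ball, which all fill the same transverse link, are smoothly isotopic.
\end{mthmb}

Auroux \cite{Au2} asked whether the Hurwitz problem for factorizations into positive Dehn twists is decidable. Theorem~A gives a negative answer for a surface with boundary. The proof of Theorem~B gives one for a closed surface.

\begin{mthmc}
There are $g$ and $l$ such that no algorithm decides whether two genus--$g$ Lefschetz fibrations over $S^2$ with $l$ critical points, given by their monodromy factorizations, are isomorphic.
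\end{mthmc}

\noindent The closest earlier result is due to Liberman and Teicher \cite{LT}, who used products of free groups to show that Hurwitz equivalence is undecidable for factorizations into \emph{arbitrary} braids. Such factorizations do not in general define complex curves or Lefschetz fibrations. Unlike Theorem~A, Theorems~B and~C do use fundamental groups to tell factorizations apart. The main point is the converse, that a derivation in a group can be imitated by Hurwitz moves (Lemma~\ref{swap}).

\section{Background}

We write $\Sigma_g^n$ for the compact oriented surface of genus $g$ with $n$ boundary components, $\Gamma_g^n$ for its mapping class group relative to the boundary, and $\mathcal{B}_n$ for the braid group. The positive Dehn twist along $c$ is $t_c$. Mapping classes are composed as functions, $[x,y]=xyx^{-1}y^{-1}$, and $\ncl{\,\cdot\,}$ denotes normal closure.

Throughout, $G$ is a fixed finitely presented group with unsolvable word problem (see \cite{Mil}), and $w$ is a word in its generators. Taking a free product if necessary, we assume that $G$ contains a nonabelian free group.

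\subsection{Factorizations and Hurwitz equivalence} \

A \emph{factorization} is a finite sequence $P$ of elements of a group. We write $P\cdot Q$ for concatenation, and $f(P)$ for the result of replacing each factor $g$ by $fgf^{-1}$. The \emph{monodromy group} of $P$ is the subgroup generated by its factors. \emph{Hurwitz equivalence}, written $\sim$, is generated by the moves $(g,h)\mapsto(ghg^{-1},g)$ on adjacent factors. If $P$ has product $p$, then
\begin{equation}\label{moves}
P\cdot Q\sim p(Q)\cdot P \qquad\text{and}\qquad p(P)\sim P .
\end{equation}
A factorization is \emph{positive} if its factors are positive Dehn twists, and \emph{quasipositive} if they are positive half-twists.

\subsection{Planar Lefschetz fibrations and Stein fillings}\label{planar} \

View $\Sigma=\Sigma_0^{n+1}$ as a disk with $n\geq 2$ holes. The \emph{type} of a simple closed curve is the set of holes it encloses, which we always assume to be nonempty. The type determines the orbit of the curve under $\Gamma_0^{n+1}$. It also determines its homology class, when the curve is oriented counterclockwise. The quotient of $\Gamma_0^{n+1}$ by the central subgroup generated by the boundary twists is the pure mapping class group of a sphere with $n+1$ marked points. This is the fundamental group of the moduli space $\mathcal{M}_{0,n+1}$ \cite{FM}.

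A positive factorization $P=(t_{c_1},\dots,t_{c_l})$ determines a Stein domain $X_P$, obtained from $\Sigma\times D^2$ by attaching Weinstein handles along the $c_i$. It fills the contact manifold supported by the open book whose monodromy is the product of $P$. Two Stein domains are \emph{deformation equivalent} if their Stein structures become homotopic after a diffeomorphism. Hurwitz equivalent factorizations give deformation equivalent domains, and these have symplectomorphic completions \cite{GP, CE}.

The completion $\widehat X_P$ is also the completion of an exact symplectic Lefschetz fibration $E\to\DD$ over the disk, with fiber $\Sigma$ and vanishing cycles $c_i$ (see \cite[\S1]{Se3}, \cite[\S\S15--16]{Se2}, \cite{GP}). The manifold $E$ carries a tame almost complex structure $J_0$ for which the projection is holomorphic. Near the boundaries of the fibers, the fibration, the symplectic form and $J_0$ are products. If $c_i=c_{i+1}$, we may arrange that the two thimbles form a Lagrangian sphere.

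Capping the boundary components of all fibers by disks gives a symplectic manifold $(\bar E,\omega)$, with a $J_0$--holomorphic fibration over $\DD$ whose regular fibers are spheres. The centers of the caps form disjoint sections $D_0,\dots,D_n$, where $D_0$ comes from the outer boundary. Each singular fiber is a union of two $(-1)$--spheres. Let $A_i$ be the class of the one in the $i$th singular fiber which misses $D_0$, and let $\Phi$ be the fiber class. Then $\Phi,A_1,\dots,A_l$ is a basis of $H_2(\bar E)$, with
\[
\Phi\cdot\Phi=\Phi\cdot A_i=0,\quad A_i\cdot A_j=-\delta_{ij},\quad c_1(\Phi)=2,\quad c_1(A_i)=1 .
\]
The handle decomposition of $X_P$ identifies its homology with a sublattice (cf.\ \cite{GGP}):
\begin{equation}\label{lattice}
H_2(X_P)=\Big\{\sum n_iA_i \ \Big|\ \sum n_i[c_i]=0\in H_1(\Sigma)\Big\}.
\end{equation}

\subsection{Braided surfaces and Lefschetz fibrations over the sphere}\label{relators} \

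A quasipositive factorization determines a braided surface in the $4$--ball, which can be realized by a complex curve \cite{Ru}. Hurwitz equivalent factorizations give isotopic surfaces. For $g\geq2$, isomorphism classes of genus--$g$ Lefschetz fibrations over $S^2$ correspond to positive factorizations of $1\in\Gamma_g=\Gamma_g^0$, up to Hurwitz equivalence and the operations $P\mapsto f(P)$ \cite{Mat}.

The \emph{relator} of a Dehn twist $t_c$ is the loop $c$. The relator of a half-twist is $y^{-1}y'$, where $y,y'$ are positive meridians of the two ends of its arc, joined to the base point through a common point of the arc. Relators are well defined up to conjugation and inversion, and the relator of $fef^{-1}$ is the image under $f$ of the relator of $e$. Suppose that the base point lies on the boundary, and that $e$ is a half-twist or a twist along a nonseparating curve. Computing in a basis adapted to $e$, one finds
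\begin{equation}\label{rel}
\ncl{x^{-1}e(x)\mid x\in\pi_1}=\ncl{\text{relator of }e}.
\end{equation}

Let $\Pi(P)$ be the fundamental group of the surface, with the marked points removed, modulo the relators of the factors of $P$. Up to isomorphism, it is invariant under Hurwitz moves and under $P\mapsto f(P)$. For a quasipositive factorization, it is the fundamental group of the complement of the braided surface.

\section{Preliminary results}

All of our Hurwitz equivalences come from the following variant of a lemma of Auroux \cite{Au1}.

\begin{lemma}\label{slide}
Let $P,Q_1,\dots,Q_r$ be factorizations with products $\psi,q_1,\dots,q_r$, and suppose that $\psi(Q_i)\sim Q_i$ for all $i$. Then the Hurwitz class of $P\cdot Q_1\cdots Q_r$ does not change if $P$ is moved past some of the $Q_i$, or is replaced by $f(P)$ with $f\in\langle q_1,\dots,q_r\rangle$.
\end{lemma}

\begin{proof}
By \eqref{moves},
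\[
P\cdot Q_i\sim\psi(Q_i)\cdot P\sim Q_i\cdot P\sim q_i(P)\cdot Q_i .
\]
The hypothesis implies that $q_i$ commutes with $\psi$. Thus $q_i^{\pm1}(P)$ again has product $\psi$, and we can iterate.
\end{proof}

Next we put the word problem of $G$ in the form that we need. The proof uses the two-generator embedding of Higman, Neumann and Neumann \cite{HNN}, with a central subgroup carried along.

\begin{lemma}\label{words}
Let $F$ be a free group of rank two. There are a subgroup $N=\ncl{r_1,\dots,r_m}$ of $F$ and a computable map $w\mapsto u_w\in[F,F]$, sending the empty word to $1$, with the following properties.
\begin{enumerate}[\rm (a)]
\item If $w=1$ in $G$, then $u_w\in[N,F]$.
\item If $w\neq1$ in $G$, then there is a homomorphism $\theta$ from $F$ to some group such that $\theta(N)=1$, and $\theta(u_w)$ is central and nontrivial.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_\nu$ be the generators of $G$, and let $p,t$ be a basis of $F$. Put $q=t^{-1}pt$ and
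\[
v_i=t^{-1}q^{-i}pq^{i}t\cdot p^{-i}q^{-1}p^{i}\qquad(1\leq i\leq \nu+1).
\]
Let the $r_j$ be the relators of $G$ evaluated at $v_1,\dots,v_\nu$, and let
\[
u_w=[\,w(v_1,\dots,v_\nu),\,v_{\nu+1}\,].
\]
Then (a) is clear.

Suppose $w\neq1$. Let $C=\langle z\rangle$ be a cyclic group whose order, finite or infinite, is that of $w$. The subgroup $\langle w\rangle\times C$ of $G\times C$ has an automorphism with $w\mapsto wz$ and $z\mapsto z$. Let $K$ be the corresponding HNN extension of $G\times C$, with stable letter $g_{\nu+1}$. Then $C$ is central in $K$, and $[w,g_{\nu+1}]=z^{-1}\neq1$.

Now regard $p,q$ as independent letters, and form $K_1=K*_C(C\times\langle p,q\rangle)$. Put $g_0=1$, and consider the two families
\[
q^{-i}pq^i\qquad\text{and}\qquad g_i\,p^{-i}qp^i\qquad(0\leq i\leq\nu+1).
\]
The retraction $K_1\to\langle p,q\rangle$ which kills $K$ sends each family to a basis of a free subgroup. Hence each family, together with $C$, generates the direct product of $C$ and a free group on that family. We can therefore form an HNN extension $K_2$ of $K_1$, with a stable letter $t$ which centralizes $C$ and satisfies $t^{-1}q^{-i}pq^it=g_i\,p^{-i}qp^i$.

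The group $K$ embeds in $K_2$, and $C$ is central in $K_2$. The case $i=0$ says that $q=t^{-1}pt$. So the obvious map $\theta\colon F\to K_2$ sends $v_i$ to $g_i$. It kills $N$ and sends $u_w$ to $z^{-1}$.
\end{proof}

The next proposition is our symplectic invariant. It rests on McDuff's analysis of ruled surfaces \cite{McD}, which also underlies \cite{We1}.

\begin{proposition}\label{sphere}
Let $P=(t_{c_1},\dots,t_{c_l})$ be a positive factorization in $\Gamma_0^{n+1}$, and let $H$ be the image of its monodromy group in $\pi_1(\mathcal{M}_{0,n+1})$. If the class $A_i-A_j$ is represented by a Lagrangian sphere in $\widehat X_P$, then the images of $t_{c_i}$ and $t_{c_j}$ are conjugate by an element of $H$.
\end{proposition}

\begin{proof}
We use the standard facts about holomorphic spheres in dimension four, for which see \cite{McD, We2}. These are positivity of intersections, the adjunction inequality, Gromov compactness, generic transversality for simple curves, and automatic transversality for embedded spheres of square at least $-1$.

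The negative Liouville flow moves the Lagrangian sphere into the interior of $E$. Let $\tau$ be the symplectic Dehn twist along it, extended by the identity to $\bar E$. By the Picard--Lefschetz formula, $\tau$ exchanges $A_i$ and $A_j$, and fixes $\Phi$.

Choose a thin collar of $\partial\DD$, and call the fibers over it \emph{outer}. Let $O\subset E$ be the open set obtained by removing the outer fibers and a thin closed collar of the boundary of each fiber. We may assume that $\tau$ is supported in $O$. Join $J_0$ to $J_1=\tau_*J_0$ by a generic path $J_t$ of $\omega$--tame structures which equal $J_0$ outside $O$. The outer fibers and the sections $D_k$ are $J_t$--holomorphic for all $t$.

\smallskip
\emph{Step 1: every simple $J_t$--sphere has $c_1\geq1$.} Every class has zero intersection with $\Phi$. So a simple $J_t$--sphere is either an outer fiber or is disjoint from all of them. In particular, Gromov compactness applies. A sphere of the second kind must meet $O$, since otherwise it would lie in a product of $\DD$ with a disk, where $\omega$ is exact. For $0<t<1$, genericity shows that its index $2c_1-2$ is at least $-1$. For $t=0,1$, it is a component of a fiber, or the image of one under $\tau$. The claim follows.

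\smallskip
\emph{Step 2: the spheres with $c_1=1$.} Suppose that such a sphere has class $k\Phi+\sum n_hA_h$. Then $2k+\sum n_h=1$, and adjunction gives $\sum n_h^2\leq1$. So the class is $A_h$ or $\Phi-A_h$ for some $h$. A sphere in one of these classes is embedded, is unique, and is automatically regular. By Step~1 it cannot degenerate. Since these spheres exist for $t=0$, they exist for all $t$ and vary smoothly.

Identify $D_0$ with $\DD$. The sphere in the class $\Phi-A_h$ meets $D_0$ in a single point $p_h(t)$, and the sphere in the class $A_h$ misses $D_0$. The points $p_1(t),\dots,p_l(t)$ are distinct, because the classes $\Phi-A_h$ are pairwise orthogonal. They lie outside the collar, and for $t=0$ they are the critical values.

\smallskip
\emph{Step 3: the spheres in the class $\Phi$.} Let
\[
\Omega=\{(t,z)\in[0,1]\times\DD \mid z\neq p_h(t)\text{ for all }h\}.
\]
We claim that for every $(t,z)\in\Omega$ there is a $J_t$--sphere in the class $\Phi$ through $z\in D_0$. Any such sphere is simple, since $\Phi\cdot D_0=1$. It is embedded by adjunction, and it is unique since $\Phi\cdot\Phi=0$.

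The set where the claim holds contains the slice $t=0$. It is open, because by automatic transversality the deformations of such a sphere foliate a neighborhood of it, for all nearby $t$. It is also closed in $\Omega$. Indeed, by Steps~1 and~2, a limit which is not a smooth sphere consists of two spheres in the classes $A_h$ and $\Phi-A_h$, and it meets $D_0$ only at $p_h(t)$. Since $\Omega$ is connected, the claim follows.

\smallskip
\emph{Step 4: the monodromy.} Each sphere in Step~3 meets each $D_k$ exactly once. Recording these $n+1$ points gives a continuous map
\[
\Omega\to\mathcal{M}_{0,n+1},\qquad (t,z)\mapsto m_t(z),
\]
which is independent of $t$ for $z\in\partial\DD$. The map $m_0$ induces the monodromy representation of the original fibration, whose image is $H$. The map $\tau$ carries $J_0$--spheres biholomorphically to $J_1$--spheres, and it fixes the sections pointwise. Hence $m_1=m_0$. Since $\tau$ exchanges $A_i$ and $A_j$, we also have $p_i(1)=p_j(0)$.

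Take a meridian $\gamma_0$ of $p_i(0)$, based on $\partial\DD$, and carry it along the isotopy of the points $p_h(t)$. We get a meridian $\gamma_1$ of $p_j(0)$, and the based loops $m_0\circ\gamma_0$ and $m_1\circ\gamma_1=m_0\circ\gamma_1$ are homotopic. The first represents an $H$--conjugate of $t_{c_i}$, and the second an $H$--conjugate of $t_{c_j}$.
\end{proof}

We now specialize to $\Gamma=\Gamma_0^7$. Let $\mathcal{Z}$ be the central subgroup generated by the seven boundary twists. Number the holes $1,\dots,6$ along a line. Let $\Sigma_L$ and $\Sigma_R$ be the round subdisks containing the holes $1,2,3$ and $4,5,6$, and let $t_L,t_R$ be the twists along their outer boundaries.

Let $F=\pi_1(\mathcal{M}_{0,4})$. By the lantern relation, $F=\langle a,b,c\mid abc=1\rangle$ is free of rank two. Here $a,b,c$ are twists along curves enclosing the three pairs of holes in a disk with three holes, and we let $a$ correspond to the first two holes. Filling in the holes $4,5,6$, or the holes $1,2,3$, and then dividing by the boundary twists, gives a homomorphism
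\[
\kappa\colon\Gamma\to F\times F
\]
which kills $\mathcal{Z}$. By lifting a basis of $F$, we choose homomorphisms $\lambda,\mu\colon F\to\Gamma$, supported in $\Sigma_L$ and $\Sigma_R$ respectively, with $\kappa\lambda(x)=(x,1)$ and $\kappa\mu(x)=(1,x)$. Their images commute.

Call a curve \emph{null} if it is boundary parallel, or if its type is $\{1,2,3\}$, or $\{4,5,6\}$, or $\{i,j\}$ with $i\leq3<j$. Twists along null curves lie in $\ker\kappa$.

\begin{lemma}\label{kernel}
The kernel of $\kappa$ is generated by the twists along null curves. Modulo $\mathcal{Z}$, each of its elements is a product of \emph{positive} twists along null curves.
\end{lemma}

\begin{proof}
The twists along null curves generate a normal subgroup $\Gamma'\subset\ker\kappa$. The group $\Gamma/\mathcal{Z}$ is the pure braid group on six strands modulo its center. It is generated by the standard twists $T_{ij}$, along curves of type $\{i,j\}$. Each $T_{ij}$ is either along a null curve, or is supported in $\Sigma_L$ or $\Sigma_R$. So $(\lambda,\mu)$ induces a surjection $F\times F\to\Gamma/\Gamma'$. Its composition with $\kappa$ is the identity, and hence $\Gamma'=\ker\kappa$.

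Modulo $\mathcal{Z}$, the usual formula for the full twist reads
\[
(T_{12})(T_{13}T_{23})\cdots(T_{16}\cdots T_{56})=1 .
\]
The first three factors have product $t_L$. Move $T_{45},T_{46},T_{56}$ to the right end, conjugating the factors that they pass. Their product is $t_R$. We obtain a relation $t_L\,t_1\cdots t_9\,t_R=1$, where the $t_k$ are positive twists, one of each type $\{i,j\}$ with $i\leq3<j$. (This is the relation given by two pencils of three lines in the plane; see \cite{PS} for this point of view.)

Thus, modulo $\mathcal{Z}$, the inverse of each of these eleven twists is a product of the other ten. Curves of the same type lie in one orbit. So, modulo $\mathcal{Z}$, the inverse of every twist along a null curve is a product of positive twists along null curves.
\end{proof}

\section{Constructions of undecidable families of fillings}

We keep the notation of Lemmas~\ref{words} and~\ref{kernel}, with the same group $F$ in both. Our planar factorizations consist of two fixed words, the first of which will be conjugated.

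\begin{lemma}\label{blocks}
There are positive factorizations $W$ and $V$ in $\Gamma$, and a curve $e$, with the following properties.
\begin{enumerate}[\rm (i)]
\item The product of $W$ is central. The last factor of $W$ and the first factor of $V$ are both $t_e$, and $\kappa(t_e)=(a,a)$.
\item The image under $\kappa$ of each factor of $W$ is $1$ or $(x,x)$. For each factor of $V$, it is $1$, $(x,x)$ or $(r_jxr_j^{-1},x)$. Here $x\in\{a,b,c\}$.
\item The monodromy group of $V$ contains $\lambda([N,F])$.
\item In $W\cdot V$, the type of $e$ occurs exactly twice, and every other type that occurs does so at least three times. All the boundary twists occur in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\{a,b,c\}$ correspond to the pair of holes $\{i,j\}$. A twist of type $\{i,j,i+3,j+3\}$ is sent by $\kappa$ to a pair of conjugates of $x$. Since $\kappa$ is onto, there is a curve $e_x$ of this type with $\kappa(t_{e_x})=(x,x)$. These three types are distinct, and are not types of null curves. Put $e=e_a$.

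As $bca=1$, the product $t_{e_b}t_{e_c}t_{e}$ lies in $\ker\kappa$. By Lemma~\ref{kernel}, there is a positive word $W'$ in twists along null curves such that
\[
W=W'\cdot(t_{e_b},t_{e_c},t_e)
\]
has its product in $\mathcal{Z}$.

Let $M\subset\Gamma$ be generated by the elements
\[
\lambda(x)\mu(x)\quad\text{and}\quad\lambda([r_j,x]),\qquad x\in\{b,c\},\ 1\leq j\leq m .
\]
Conjugation by $\lambda(x)\mu(x)$ acts on $\lambda(F)$ as conjugation by $\lambda(x)$. Since $b$ and $c$ generate $F$, the $[r_j,x]$ normally generate $[N,F]$. Hence $M\supset\lambda([N,F])$.

Put $e_{x,j}=\lambda(r_j)(e_x)$, so that $\kappa(t_{e_{x,j}})=(r_jxr_j^{-1},x)$. The generators of $M$ have the same images under $\kappa$ as $t_{e_x}$ and $t_{e_{x,j}}t_{e_x}^{-1}$. By Lemma~\ref{kernel}, there is therefore a finite set $\mathcal{S}$, consisting of null curves and the curves $e_x,e_{x,j}$ for $x\in\{b,c\}$, whose twists generate a group containing $M$. Enlarge $\mathcal{S}$ to include the boundary curves and the curves of $W'$. Let $V$ consist of $t_e$, followed by three copies of the twist along each curve of $\mathcal{S}$. Then (i)--(iv) hold.
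\end{proof}

For each word $w$, put
\[
P_w=\lambda(u_w)(W)\cdot V,\qquad X_w=X_{P_w}.
\]
As $W$ and $V$ are fixed, $P_w$ is computable from $w$. By (i), its product does not depend on $w$. Hence all the $X_w$ fill the same planar contact $3$--manifold $(Y,\xi)$. Write $P_\emptyset=W\cdot V$ and $X_\emptyset$ for the case of the empty word. If $W$ has length $i$, the $i$th and $(i+1)$st curves of $P_w$ have the same type, so \eqref{lattice} gives a class
\[
\zeta=A_i-A_{i+1}\in H_2(X_w).
\]
After listing the words $w$, the following theorem gives Theorem~A.

\begin{theorem}\label{main1}
Each $X_w$ is simply connected, and is homeomorphic to $X_\emptyset$ by a map which is the identity on $Y$ and preserves $c_1$. The following are equivalent.
\begin{enumerate}[\rm (1)]
\item $w=1$ in $G$.
\item $P_w$ is Hurwitz equivalent to $P_\emptyset$.
\item $X_w$ is Stein deformation equivalent to $X_\emptyset$.
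\item $\widehat X_w$ is symplectomorphic to $\widehat X_\emptyset$.
\item The class $\zeta$ is represented by a Lagrangian sphere in $\widehat X_w$.
\end{enumerate}
\end{theorem}

\begin{proof}
The boundary curves of the page are vanishing cycles, so $X_w$ is simply connected. By \eqref{lattice} it is negative definite, so $Y$ is a rational homology sphere.

Corresponding curves of $P_w$ and $P_\emptyset$ have the same type. Hence \eqref{lattice} gives an isometry $H_2(X_w)\to H_2(X_\emptyset)$ which preserves $c_1$. The group $H_2(X_w,Y)$ is generated by the cocores of the $2$--handles. With suitable orientations, the $h$th cocore pairs with $\sum n_kA_k$ to give $n_h$, and its boundary is homologous in $Y$ to the $h$th curve of $P_w$, placed on a page. That class depends only on the type of the curve. So the isometry induces the identity on $H_1(Y)$.

By Boyer \cite[Theorem 0.7, Proposition 0.8]{Bo}, if two simply connected smooth $4$--manifolds are bounded by the same rational homology sphere, then an isometry which induces the identity on $H_1$ of the boundary is realized by a homeomorphism relative to the boundary. This proves the first assertion.

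\smallskip
(1)$\Rightarrow$(2). By Lemma~\ref{words}(a) and Lemma~\ref{blocks}(iii), $\lambda(u_w)$ lies in the monodromy group of $V$. The product of $W$ is central, so we can apply Lemma~\ref{slide}, taking for the $Q_i$ the individual factors of $V$.

\smallskip
(2)$\Rightarrow$(3)$\Rightarrow$(4). See Section~\ref{planar}.

\smallskip
(4)$\Rightarrow$(5). By \eqref{lattice}, the classes of square $-2$ in $H_2(X_w)$ are the $A_h-A_k$ with $h\neq k$, for which the two curves have the same type. By Lemma~\ref{blocks}(iv), $\pm\zeta$ are the only such classes that are orthogonal to every class of square $-2$ not proportional to them. So a symplectomorphism must send $\zeta$ to $\pm\zeta$. In $\widehat X_\emptyset$, the class $\zeta$ is represented by the Lagrangian sphere coming from the two adjacent factors $t_e$.

\smallskip
(5)$\Rightarrow$(1). Suppose that $w\neq1$, and put $u=u_w$. Let $\theta$ be given by Lemma~\ref{words}(b). Let $\Theta$ be the product of $\theta$ with the abelianization map $F\to\Z^2$, and consider the subgroup
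\[
F\times_\Theta F=\{(g,h)\in F\times F\mid\Theta(g)=\Theta(h)\}.
\]
By Lemma~\ref{blocks}(ii), each factor of $P_w$ is sent by $\kappa$ to one of
\[
1,\qquad (x,x),\qquad (r_jxr_j^{-1},x),\qquad (uxu^{-1},x).
\]
Since $\Theta(r_j)$ and $\Theta(u)$ are central, $\kappa$ maps the whole monodromy group of $P_w$ into $F\times_\Theta F$.

The $i$th and $(i+1)$st factors of $P_w$ are sent to $(uau^{-1},a)$ and $(a,a)$. If (5) holds, then by Proposition~\ref{sphere} there is $(g,h)\in F\times_\Theta F$ with
\[
gag^{-1}=uau^{-1},\qquad hah^{-1}=a .
\]
The centralizer of $a$ in $F$ is $\langle a\rangle$. So $g\in u\langle a\rangle$ and $h\in\langle a\rangle$, and therefore $\Theta(u)=\Theta(a)^k$ for some $k$. Since $u\in[F,F]$, the $\Z^2$--component gives $k=0$. Then $\theta(u)=1$, a contradiction.
\end{proof}

\begin{remark}[Smooth versus symplectic]
We do not know whether $X_w$ is diffeomorphic to $X_\emptyset$ when $w\neq1$. If this never happens, then the diffeomorphism problem is undecidable for compact simply connected $4$--manifolds, even within one homeomorphism type. If it does happen, then the smooth manifold $X_\emptyset$ carries two Stein structures with contactomorphic boundaries whose completions are not symplectomorphic. By Theorem~\ref{main1}, at least one of these two statements is true.
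\end{remark}

\smallskip
We turn to Theorems~B and~C, which we prove together. A \emph{swap} in a group consists of a subgroup $B$ and a factorization $U$, with product $s$, such that both $sBs^{-1}$ and $s^2$ commute with $B$ elementwise. For a list $\dd=(d_1,\dots,d_r)$ of elements of $B$, put
\[
P(\dd)=(U\cdot U)\cdot d_1(U\cdot U)\cdots d_r(U\cdot U).
\]
Its product is $s^{2r+2}$, whatever the $d_j$ are. Let $\dd^+$ be the list $\dd$ followed by all the products $d_jd_i$.

\begin{lemma}\label{swap}
Let $D=\langle d_1,\dots,d_r\rangle$, and let $f_1,\dots,f_q\in[D,D]$. Then
\[
P(\dd^+,1,\dots,1)\sim P(\dd^+,f_1,\dots,f_q),
\]
where the two lists have the same length.
\end{lemma}

\begin{proof}
For $d\in B$, we have $s^2(d(U))=d(s^2(U))\sim d(U)$ by \eqref{moves}. So Lemma~\ref{slide} applies to any one block $U\cdot U$, taking for the $Q_i$ the halves of the other blocks. Thus we may conjugate each of the last $q$ blocks by any element of the group $\Lambda$ generated by $s$ and the $dsd^{-1}$, for $d$ in $\dd^+$. It remains to show that $[D,D]\subset\Lambda$.

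Write $\bar d=sds^{-1}$. For $d$ in $\dd^+$, the group $\Lambda$ contains $\hat d=[d,s]=d\,\bar d^{-1}$. Since $sBs^{-1}$ commutes with $B$,
\[
\hat d_i\,\hat d_j\,\big(\widehat{d_jd_i}\big)^{-1}=[d_i,d_j].
\]
For the same reason, conjugation by $\hat d_j$ acts on $B$ as conjugation by $d_j$. So $\Lambda\cap B$ is normalized by $D$ and contains all the $[d_i,d_j]$. Hence it contains $[D,D]$.
\end{proof}

We use two swaps. In both, $B$ consists of the mapping classes supported in a subsurface $S$ with connected boundary. We write $\pi$ for the fundamental group of $S$, with the marked points removed, based on $\partial S$.

\smallskip
\noindent\emph{The braid swap.} Consider the double cover $z\mapsto z^2$ of the disk. In the target, take a subdisk $\Delta$ which misses $0$ and contains $n$ marked points. Join $0$ to $\partial\Delta$ by a segment, and continue the segment by disjoint paths to the marked points. Let $\gamma_j$ be the boundary of a neighborhood of the path from $0$ to the $j$th point. With a suitable ordering, the formula for the full twist gives
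\[
t_{\gamma_1}\cdots t_{\gamma_n}=t_{\partial D^2}\,t_{\partial\Delta}^{-1}
\]
in the braid group of the $n$ points and $0$.

Lift this identity to $\mathcal{B}_{2n}$. The disk $\Delta$ lifts to two disks $S$ and $S'$. Each $t_{\gamma_j}$ lifts to a positive half-twist along the preimage of the $j$th path, and we let $U$ be the sequence of these half-twists. The twist $t_{\partial D^2}$ lifts to a half rotation which exchanges $S$ and $S'$. Hence $s$ exchanges $S$ and $S'$, and $s^2=t_{\partial D^2}\,t_{\partial S}^{-2}\,t_{\partial S'}^{-2}$. So we have a swap.

With base point $0$, the fundamental group of the punctured disk is $\pi*\iota(\pi)$, where $\iota$ is the deck transformation. The relators of $U$ identify $x$ with $\iota(x)$ for all $x\in\pi$.

\smallskip
\noindent\emph{The closed swap.} We use the relation of Matsumoto \cite{Mat}, Cadavid \cite{Ca} and Korkmaz \cite{Ko}. For $h\geq2$, there is a positive factorization $U=(t_{B_0},\dots,t_{B_{2h}},t_C)$ in $\Gamma_{2h}$, where $C$ separates the surface into two halves of genus $h$, such that:
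\begin{itemize}
\item the product of $U$ is represented by an involution $\iota$ which exchanges the two halves and has two fixed points, both on $C$;
\item $\Pi(U)$ is isomorphic to $\pi_1(\Sigma_h)$.
\end{itemize}
Taking $S$ to be one of the halves, we get a swap with $s^2=1$.

Put the base point at a fixed point of $\iota$. We check that the relators of $U$ have the effect of killing $\partial S$ and identifying $x$ with $\iota(x)$ for all $x\in\pi$. Each factor of $U$ acts on $\Pi(U)$ by an inner automorphism, and hence so does $\iota$. As $\Pi(U)$ is centerless and torsion-free, and $\iota^2=1$, this action is trivial. So $\Pi(U)$ is a quotient of
\[
\pi_1(\Sigma_{2h})/\ncl{C,\ x^{-1}\iota(x)}\cong\pi_1(\Sigma_h).
\]
Since surface groups are Hopfian, this quotient map is an isomorphism.

\smallskip
In both cases an element $d\in B$ fixes $\iota(\pi)$, so the relators of $d(U)$ identify $d(x)$ with $\iota(x)$. Therefore
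\begin{equation}\label{coinv}
\Pi(P(\dd))\cong\pi_0\big/\ncl{x^{-1}d_j(x)\mid x\in\pi,\ 1\leq j\leq r},
\end{equation}
where $\pi_0=\pi$ for the braid swap and $\pi_0=\pi/\ncl{\partial S}$ for the closed swap.

We also need the Adian--Rabin construction (see \cite[\S3]{Mil}). It computes from $w$ a presentation
\[
G_w=\langle x_1,\dots,x_k\mid R_1,\dots,R_{k'}\rangle ,
\]
with $k$ and $k'$ independent of $w$, such that $G_w$ is trivial if $w=1$ in $G$, and contains $G$ otherwise.

\begin{theorem}\label{main2}
There are pairs of factorizations $Q_w,Q'_w$, computable from $w$, of a fixed length and with a fixed product, such that:
\begin{enumerate}[\rm (1)]
\item if $w=1$ in $G$, then $Q_w$ and $Q'_w$ are Hurwitz equivalent;
\item if $w\neq1$ in $G$, then $\Pi(Q'_w)$ is solvable and $\Pi(Q_w)$ is not.
\end{enumerate}
They can be taken to be quasipositive factorizations in $\mathcal{B}_{4k+4}$, or to be positive factorizations of the identity in $\Gamma_{4k}$.
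\end{theorem}

By Section~\ref{relators}, the first case gives Theorem~B and the second gives Theorem~C.

\begin{proof}
Use the braid swap with $n=2k+2$, or the closed swap with $h=2k$. Choose two disjoint subsurfaces $T,T'\subset S$, each with connected boundary, so that their complement is a pair of pants with no marked points. In the braid case each is a disk with $k+1$ marked points, and in the closed case each has genus $k$. Then $\pi=\pi_1(T)*\pi_1(T')$. Let $Z\in\pi_1(T)$ be the class of $\partial T$.

Let $L$ be the free group on $x_1,\dots,x_k$. We define a surjection $\rho\colon\pi\to L$ which kills $\partial T$ and $\partial T'$, and hence factors through $\pi_0$. We also choose finitely many elements $e_i\in B$, each a half-twist or a nonseparating Dehn twist, whose relators lie in $\ker\rho$.

\smallskip
\emph{Braid case.} Let $y_0,\dots,y_k$ and $y'_0,\dots,y'_k$ be standard meridians in $T$ and $T'$, with $Z=y_0\cdots y_k$. Put $\rho(y_j)=\rho(y'_j)=x_j$, where $x_0=(x_1\cdots x_k)^{-1}$. For each $j$, joining the paths which define $y_j$ and $y_j'$ gives a half-twist with relator $y_j^{-1}y'_j$. Its conjugate by a suitable one of $t_{\partial T}^{\pm1}$ has relator $(Z^{-1}y_jZ)^{-1}y'_j$. Let the $e_i$ be these $2k+2$ half-twists.

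\smallskip
\emph{Closed case.} Let $y_j,z_j$ and $y'_j,z'_j$, for $1\leq j\leq k$, be standard generators for the handles of $T$ and $T'$. Orient $y'_j$ so that $y_j^{-1}y'_j$ is represented by a simple closed curve. Put $\rho(y_j)=\rho(y'_j)=x_j$ and $\rho(z_j)=\rho(z'_j)=1$. Let the $e_i$ be the twists along $z_j$, $z'_j$ and $y_j^{-1}y'_j$.

\smallskip
In both cases $\rho\circ e_i=\rho$, by \eqref{rel}. We now define two homomorphisms $\alpha,\beta\colon L\to B$. We describe their action on
\[
\pi/\ncl{Z}=A*\pi_1(T'),\qquad\text{where }A=\pi_1(T)/\ncl{Z}.
\]
Let $\alpha(x_j)$ be a map, supported outside $T$, which pushes $T$ once around the loop $y'_j$. Let $\beta(x_j)$ be a map, supported in $T$, which pushes $\partial T$ once around the loop $y_j$. Each is a lift of a point-pushing map \cite[\S4.2]{FM}, obtained by collapsing $T$ or $\partial T$ to a point. Both act trivially on the factor $\pi_1(T')$. With suitable directions of pushing, they act on $v\in A$ by
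\[
\alpha(x_j)\colon v\mapsto (y'_j)^{-1}\,v\,y'_j,\qquad
\beta(x_j)\colon v\mapsto y_j\,v\,y_j^{-1}.
\]
The groups $\alpha(L)$ and $\beta(L)$ commute, since their supports are disjoint. The formulas show that $\rho\circ\alpha(x_j)\beta(x_j)=\rho$. They also show that, for any $R\in L$, the maps $\rho\circ\alpha(R)$ and $\rho$ agree modulo $\ncl{R}$.

Let $\dd_w$ be the list of all the elements
\[
e_i,\qquad \alpha(x_j)\beta(x_j)\quad(1\leq j\leq k),\qquad \alpha(R_j)\quad(1\leq j\leq k').
\]
Let $f_1,\dots,f_q$ be the commutators $[\alpha(x_j),e_i]$, and put
\[
Q_w=P(\dd_w^+,1,\dots,1),\qquad Q'_w=P(\dd_w^+,f_1,\dots,f_q).
\]
Their length and their product do not depend on $w$.

\smallskip
Suppose that $w=1$, and let $D$ be the group generated by $\dd_w$. Conjugation by $\alpha(x_j)\beta(x_j)$ acts on $\alpha(L)$ as conjugation by $\alpha(x_j)$. So $D$ contains $\alpha(\ncl{R_1,\dots,R_{k'}})$, which is all of $\alpha(L)$ since $G_w$ is trivial. Thus each $f_i$ lies in $[D,D]$, and Lemma~\ref{swap} gives (1).

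\smallskip
Suppose that $w\neq1$. Every entry of $\dd_w^+$ preserves the composition $\pi\to L\to G_w$. By \eqref{coinv}, $\Pi(Q_w)$ maps onto $G_w$. This group contains a nonabelian free group, so $\Pi(Q_w)$ is not solvable.

Finally, consider $\Pi(Q'_w)$ as a quotient of $\pi$. The elements $d\in B$ such that $d(x)=x$ in this quotient, for all $x\in\pi$, form a subgroup. By \eqref{coinv}, it contains the $e_i$ and the $[\alpha(x_j),e_i]$, and hence also the conjugates $\alpha(x_j)e_i\alpha(x_j)^{-1}$. By \eqref{rel}, the relators of all the $e_i$ and of these conjugates are trivial in $\Pi(Q'_w)$.

In the braid case, the relators of the $e_i$ say that $y'_j=y_j$ and that $Z$ is central. In the closed case, they say that $y'_j=y_j$ and $z_j=z'_j=1$, so that $Z=1$. In either case $\Pi(Q'_w)/\langle Z\rangle$ is generated by $y_1,\dots,y_k$. Applying $\alpha(x_j)$ to the relator $y_i^{-1}y'_i$ gives, in this quotient,
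\[
y_j^{-1}y_iy_j=y_i\qquad(1\leq i,j\leq k).
\]
So $\Pi(Q'_w)$ is a central extension of an abelian group, and is solvable. This proves (2).
\end{proof}

\begin{remark}[The range of the results]
The number of strands in Theorem~B and the genus in Theorem~C depend on the presentation of $G$, and we have not tried to make them small. For each fixed $3$--braid the Hurwitz problem is decidable, because there are finitely many classes \cite{Or} and each of them can be enumerated. We do not know what happens for $4$--braids. The fibrations in Theorem~C are twisted fiber sums, and they have some reducible fibers. Our arguments do not settle the Hurwitz problem for Lefschetz \emph{pencils}, which is also part of the question in \cite{Au2}. They also leave open the symplectomorphism problem for \emph{closed} simply connected $4$--manifolds.
\end{remark}

\end{document}
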